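# The Poisson boundary of reductive linear groups over arbitrary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the Poisson boundary of every finite entropy random walk on a linear group with reductive Zariski closure, in characteristic zero. It is a product of flag varieties over completions of the field. The same holds in positive characteristic, apart from a torsion case in which the statement can fail. No discreteness, arithmeticity, proximality, finite generation or moment condition is assumed. For finitely generated groups, finitely many completions suffice. We deduce that asymptotic entropy is continuous.

## 1. Introduction

Let $\mu$ be a countably supported probability measure on $\mathrm{GL}_d(K)$ with finite entropy $H(\mu)$. Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $w_n=g_1\cdots g_n$. The theory of Furstenberg and Guivarc'h–Raugi [GR] attaches a limit flag to the sequence $(w_n)$. The identification problem asks whether limit flags describe all of its asymptotic behaviour, that is, whether they give the Poisson boundary.

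### Known results

* **Discrete subgroups of semisimple Lie groups.** The answer is yes under a first moment condition, by Ledrappier [L] and Kaimanovich, and under a logarithmic moment condition, by Kaimanovich [K]. Péneau [P] developed a quantitative theory of limit flags without moments and conjectured that finite entropy suffices. Chawla, Forghani, Frisch and Tiozzo [CFFT2] proved this for Zariski dense discrete subgroups.
* **Rational matrices.** Brofferio and Schapira [BS] identified the boundary for $\mathrm{GL}_d(\mathbb Q)$ with a product of real and $p$-adic flag varieties. They assume a finite adelic first moment, but no irreducibility.
* **Rank one.** The theorem of [CFFT1] on acylindrically hyperbolic groups covers some further linear groups.

The higher rank proofs count group elements in balls, so they need the group to be discrete in a locally compact group. To my knowledge, the boundary was unknown for a general dense subgroup of $\mathrm{SL}_3(\mathbb R)$, and for $\mathrm{SL}_3(\mathbb Z[z])$, even for simple random walk.

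### New results

Let $\Gamma^+$ and $\Gamma$ be the semigroup and the group generated by the support of $\mu$. We replace $K$ by the algebraic closure of the field generated by the matrix entries. Thus **$K$ is countable and algebraically closed**. Let $G$ be the Zariski closure of $\Gamma$, which is also that of $\Gamma^+$.

We assume that $G^0$ is reductive. This holds whenever $\Gamma$ acts completely reducibly on $K^d$, and in particular for every irreducible measure on $\mathrm{GL}_d(\mathbb R)$ or $\mathrm{GL}_d(\mathbb C)$. The walk induced on the finite index subgroup $\Gamma\cap G^0$ has finite entropy and the same Poisson boundary (see [F]). So we also assume that **$G$ is connected**.

For an absolute value $v$ on $K$, let $K_v$ be the completion and $\kappa_v$ the Cartan projection. Let $\Theta_v$ be the set of simple roots $\alpha$ such that $\alpha\circ\kappa_v$ is unbounded on $\Gamma^+$. Let $\mathcal F_v$ be the flag variety of $G$ of type $\Theta_v$ over $K_v$. For $G=\mathrm{SL}_d$, its flags have a subspace of dimension $i$ exactly when the ratio of the $i$-th and $(i+1)$-th singular values is unbounded on $\Gamma^+$.

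We show in Section 4 that, for $x\in\mathcal F_v$, the sequence $w_nx$ converges in probability to a *limit flag* $\xi_v$ that does not depend on $x$.

**Theorem A.** *Let $H(\mu)<\infty$ and let $G$ be connected and reductive. In positive characteristic, assume that the image of $\Gamma$ in each simple factor of the adjoint group is not a torsion group; this is automatic if $\Gamma$ is finitely generated. Then there is a countable set $S$ of absolute values on $K$ such that*
$$\Big(\prod_{v\in S}\mathcal F_v,\ \text{law of }(\xi_v)_{v\in S}\Big)$$
*is the Poisson boundary of $(\Gamma,\mu)$. If $\Gamma$ is finitely generated, $S$ can be taken finite.*

The next theorem says which absolute values suffice. A *product formula* on $K$ is a family of absolute values indexed by a $\sigma$-finite measure space $(M,\lambda)$ such that, for every $a\in K^\times$, the function $v\mapsto\log|a|_v$ is integrable with integral zero (compare [CM]). Archimedean absolute values are always normalized to come from embeddings $K\to\mathbb C$.

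**Theorem B.** *Let $H(\mu)<\infty$, let $G$ be connected and reductive, and let $(M,\lambda)$ be a product formula on $K$. Suppose that the image of $\Gamma^+$ in each simple factor of the adjoint group is unbounded for a set of $v\in M$ of positive measure. Then the flags $(\xi_v)_{v\in M}$ generate the Poisson boundary.*

Here are three special cases. In the first two, $\mu$ is any finite entropy measure whose support generates the group as a semigroup.

1. The boundary of $\mathrm{SL}_d(\mathbb Q)$ is $\prod_{p\le\infty}\mathrm{Flag}(\mathbb Q_p^d)$.
2. Let $R$ be a countable integral domain with fraction field $F$. The boundary of $\mathrm{SL}_d(R[z])$ is the single flag variety $\mathrm{Flag}\big(F((1/z))^d\big)$. This covers $\mathrm{SL}_d(\mathbb Z[z_1,\dots,z_k])$.
3. For a finitely generated dense subgroup of $\mathrm{SL}_d(\mathbb R)$ or $\mathrm{SO}(d)$, the boundary is a finite product of flag varieties.

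Write $h(\mu)=\lim H(\mu^{*n})/n$ for the asymptotic entropy.

**Corollary C.** *Let $\mu$ be as in Theorem A. If probability measures $\mu_i$ on $G(K)$ satisfy $\mu_i\to\mu$ pointwise and $H(\mu_i)\to H(\mu)$, then $h(\mu_i)\to h(\mu)$.*

For Zariski dense discrete subgroups of $\mathrm{SL}_d(\mathbb R)$, continuity is due to Silva [S].

None of the hypotheses of Theorem A can simply be dropped.

* The conclusion can fail for infinite entropy, already on free groups [CF].
* The group $\mathbb Z\wr\mathbb Z^3<\mathrm{GL}_2(\mathbb C)$ has solvable Zariski closure, hence no nontrivial flag variety. Yet simple random walk on it has nontrivial boundary [KV].
* The field $\overline{\mathbb F}_p$ has only the trivial absolute value. Yet $\mathrm{PGL}_2(\overline{\mathbb F}_p)$ carries a finite entropy measure with nontrivial boundary [FHTV].

For discrete subgroups of real groups, [CFFT2] gives the sharper statement that the real place alone suffices. We neither use nor reprove it.

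### Method

Take two copies $w_n,w_n'$ of the walk with the same limit flags and the same small amount of side information. We first show that the *height* of $w_n^{-1}w_n'$ is small compared with that of $w_n$. There may be infinitely many elements of small height, so we cannot count them. Instead, the product formula places $w_n^{-1}w_n'$ in several proper subalgebras. These are in general position, which forces $w_n=w_n'$ with probability bounded below.

The use of side information follows the pin-down method of [CFFT1, CFFT2]. The notion of alignment is that of [P], which goes back to [AMS]. Section 6 is inspired by asymptotic acylindricality [MT] and by Breuillard's use of heights [Br]. The choice of absolute values follows Tits [T].

## 2. Preliminaries

### 2.1. Entropy

For a discrete random variable $X$, write $\mathbb P[X]$ and $\mathbb P[X\mid\cdot\,]$ for the probability and conditional probability of the value taken by $X$. Let $\theta$ be the shift on sequences of increments. We use two facts.

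**(E1)** ([K, §§4.2–4.6].) Let $\xi$ be a measurable function of the increments with values in a standard Borel $\Gamma$-space, such that $\xi=g_1\cdot(\xi\circ\theta)$ almost surely. Then
$$-\tfrac1n\log\mathbb P[w_n\mid\xi]\ \longrightarrow\ h(\mu\mid\xi):=h(\mu)-I(g_1;\xi)$$
almost surely and in $L^1$, where $I$ is mutual information. Moreover, $\xi$ generates the Poisson boundary if and only if $h(\mu\mid\xi)=0$.

**(E2)** The unordered multiset $Z_N$ of $N$ independent samples from a finite entropy law satisfies $H(Z_N)=o(N)$.

To prove (E2), fix a finite set $\Phi$ of values. Then $Z_N$ is determined by the multiplicities of the values in $\Phi$, together with the sample sequence in which all values in $\Phi$ are replaced by one symbol. Hence $H(Z_N)\le|\Phi|\log(N+1)+N\epsilon_\Phi$, where $\epsilon_\Phi\to0$ as $\Phi$ exhausts the values.

### 2.2. Product formulas

Suppose that $K$ is an algebraic closure of $K_0$, where $K_0$ is $\mathbb Q$ or a rational function field $F(z)$. Take the usual normalized places $p$ of $K_0$, trivial on $F$ in the second case, and extend each to $K$. For $\sigma\in\mathrm{Aut}(K/K_0)$ put $|a|_{(p,\sigma)}=|\sigma a|_p$. Let $\lambda$ be counting measure times Haar probability measure.

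The average of $\log|\sigma a|_p$ over $\sigma$ is $\log|N_{K_0(a)/K_0}(a)|_p/[K_0(a):K_0]$. So this is a product formula, which we call the *standard* one over $K_0$.

Call a function of the absolute value $v$ *tame* if it has the form $C\sum_{a\in\Phi}\log^+|a|_v$, with $C\ge0$ and $\Phi\subset K$ finite. A tame function is integrable for every product formula. Taking $\Phi=\{2\}$ shows that the indicator of the archimedean places is tame. A finite sum of tame functions is bounded by a tame function.

### 2.3. Norms and heights

**Until Section 7, $G$ is simple and adjoint.** In particular, $G(K)$ is simple as an abstract group. The letter $C$ denotes constants depending only on $G$.

Fix a Chevalley form of $G$, with maximal torus $T$, Borel subgroup $TU$ and set of simple roots $\Delta$. Fix an integer $q\ge1$ such that $\chi_\alpha=q\varpi_\alpha$ is a character of $T$ for every fundamental weight $\varpi_\alpha$. Let $(\rho_\alpha,V_\alpha)$ be the irreducible representation with highest weight $\chi_\alpha$. By Burnside's theorem, $\rho_\alpha(G)$ spans $\mathrm{End}\,V_\alpha$.

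Let $e_\alpha$ be a highest weight vector. Let $f_\alpha$ be the linear form that equals $1$ on $e_\alpha$ and vanishes on the other weight spaces.

We choose a subgroup $\mathcal K_v\subset G(K_v)$ and a $\mathcal K_v$-invariant norm on $V_\alpha\otimes K_v$ as follows.

* If $v$ is nonarchimedean, $\mathcal K_v$ is the group of integral points. We use the sup norm in a weight basis of a fixed invariant lattice (of the $\mathbb F_p$-form, in characteristic $p$).
* If $v$ is archimedean, $\mathcal K_v$ is the standard compact form. We use a fixed invariant Hermitian norm with rational Gram matrix in that basis.

In both cases the weight spaces are orthogonal, we may take $\|e_\alpha\|=\|f_\alpha\|=1$, and the norm agrees with the sup norm up to the exponential of a tame function. We use the Cartan and Iwasawa decompositions
$$G(K_v)=\mathcal K_v\,T(K_v)\,\mathcal K_v=T(K_v)\,U(K_v)\,\mathcal K_v.$$
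In the nonarchimedean case these hold for arbitrary real valuations [BT, §7].

Let $\mathfrak a=\mathrm{Hom}(X^*(T),\mathbb R)$, with norm $|y|=\sum_\alpha|\chi_\alpha(y)|$. Each $a\in T(K_v)$ defines $\log|a|\in\mathfrak a$. The Cartan projection $\kappa_v(g)$ is the dominant vector $\log|a|$ such that $g\in\mathcal K_va\mathcal K_v$. Thus $\log\|\rho_\alpha g\|_v=\chi_\alpha(\kappa_v(g))\ge0$. Put
$$\ell_v(g)=\sum_\alpha\log\|\rho_\alpha g\|_v=|\kappa_v(g)|.$$

The function $\ell_v$ is subadditive and $\mathcal K_v$-bi-invariant. It is invariant under inversion, because the opposition involution permutes the $\chi_\alpha$. Since $G$ is simple, each $\chi_\alpha$ is a combination of all the simple roots with positive coefficients. Hence
$$\ell_v(g)\le C\log\|\rho_\alpha g\|_v\qquad\text{for each }\alpha.\tag{1}$$

Given a product formula, define the *height* of $g\in G(K)$ by
$$\mathrm{ht}(g)=\int\ell_v(g)\,d\lambda(v).$$
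The integrand is measurable because $K$ is countable, and it is bounded by a tame function. So the height is finite, subadditive and invariant under inversion.

When $v$ and $\alpha$ are fixed, we write $g$ for $\rho_\alpha(g)$ and put $\mathrm{gap}(g)=\log(\|g\|^2/\|\wedge^2g\|)$. Every weight of $V_\alpha$ other than $\chi_\alpha$ is at most $\chi_\alpha-\alpha$, and $\chi_\alpha-q\alpha$ is a weight. Hence
$$\alpha(\kappa_v(g))\le\mathrm{gap}(g)\le q\,\alpha(\kappa_v(g)).\tag{2}$$
As in [P], submultiplicativity on $\wedge^2V_\alpha$ gives
$$\|gg'g''\|\ge e^{-t}\|g\|\|g'\|\|g''\|\ \Longrightarrow\ \mathrm{gap}(gg'g'')\ge\mathrm{gap}(g)+\mathrm{gap}(g')+\mathrm{gap}(g'')-2t.\tag{3}$$

## 3. Alignment at all places

The first lemma is a uniform version of Furstenberg's maximal mass argument. Statements of this kind are known. We give a proof valid over any field.

**Lemma 1.** *For every finite dimensional space $W$ of regular functions on $G$,*
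$$\sup_{0\ne\varphi\in W}\mathbb P(\varphi(w_n)=0)\longrightarrow0.$$

*Proof.* Enlarge $W$ so that it is stable under left translations. For a subspace $E\subset W$, let $E^\circ\subset G$ be its common zero set. If $E$ is nonzero and $G$-invariant, then $E^\circ$ is empty. Put $p_j(n)=\sup_{\dim E=j}\mathbb P(w_n\in E^\circ)$. The identity
$$\mathbb P(w_{i+n}\in E^\circ)=\sum_s\mu^{*i}(s)\,\mathbb P\big(w_n\in(s^{-1}E)^\circ\big)\tag{4}$$
shows that $p_j(n)$ decreases to a limit $p_j$. Suppose that $p_1>0$, and take $j$ maximal with $p_j>0$. Then $j<\dim W$. Fix an integer $R>1/p_j$.

Let $\Sigma_i$ be the support of $\mu^{*i}$, and put
$$Y_i=\{E\in\mathrm{Gr}_j(W):\#\Sigma_i^{-1}E\le R\}.$$
These sets are Zariski closed. Since $\Sigma_{i+l}^{-1}E\supset s^{-1}\Sigma_i^{-1}E$ for $s\in\Sigma_l$, the number $\#\Sigma_i^{-1}E$ is nondecreasing in $i$. So the $Y_i$ decrease, and they are constant from some index $i$ on.

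We claim that every $E\in Y_i$ is $G$-invariant. Choose $n$ such that $O=\Sigma_n^{-1}E$ has maximal cardinality. Then $s^{-1}O=\Sigma_{n+l}^{-1}E$ for every $s\in\Sigma_l$. Hence $(ss')^{-1}O=(s's)^{-1}O$ for all $s,s'\in\Gamma^+$, and by density for all $s,s'\in G$. As $G$ is perfect, it preserves the finite set $O$. As $G$ is connected, it fixes each element of $O$. This proves the claim.

By Noetherianity, there is a finite set $\Sigma\subset\Sigma_i$ such that $\#\Sigma^{-1}E>R$ for all $E\notin Y_i$. Choose $j$-dimensional subspaces $E_n$ with $\mathbb P(w_{i+n}\in E_n^\circ)\to p_j$. For large $n$ they are not invariant, so they lie outside $Y_i$. Every probability on the right of (4) is at most $p_j(n)$. Therefore
$$\mathbb P\big(w_n\in(s^{-1}E_n)^\circ\big)\to p_j\qquad\text{for each }s\in\Sigma.$$
At least $R$ of the subspaces $s^{-1}E_n$ are distinct. The corresponding events intersect pairwise with probability at most $p_{j+1}(n)\to0$. Thus $Rp_j\le1$, a contradiction. ∎

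**Lemma 2.** *For every $\eta>0$ there are an integer $n_0$ and a tame function $t$ such that, for all $v$, all $\alpha$, and all nonzero $A,A'\in\mathrm{End}(V_\alpha\otimes K_v)$,*
$$\mathbb P\big(\|Aw_{n_0}A'\|<e^{-t(v)}\|A\|\|w_{n_0}\|\|A'\|\big)\le\eta.\tag{5}$$
*Consequently, for $n\ge n_0$, each of the inequalities*
$$\|Aw_nA'\|\ge e^{-t(v)}\|Aw_n\|\|A'\|,\qquad\|Aw_nA'\|\ge e^{-t(v)}\|A\|\|w_nA'\|\tag{6}$$
*holds with probability at least $1-\eta$. The same is true when $A'$ is a nonzero vector.*

*Proof.* By Lemma 1, choose $n_0$ such that, for every $\alpha$, the matrix $\rho_\alpha(w_{n_0})$ lies in any given hyperplane of $\mathrm{End}\,V_\alpha$ with probability at most $\eta/2$. Choose a finite set $\Phi\subset G(K)$ with $\mathbb P(w_{n_0}\notin\Phi)\le\eta/2$.

Take a unit covector $f$ and a unit vector $x$ with $\|fA\|=\|A\|$ and $\|A'x\|=\|A'\|$. Some elementary matrix $X$ satisfies $|fAXA'x|\ge e^{-c(v)}\|A\|\|A'\|$, where $c$ is a fixed tame function.

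Express the elementary matrices in each basis of $\mathrm{End}\,V_\alpha$ contained in $\rho_\alpha(\Phi)$. Only finitely many coefficients occur, and they lie in $K$. Hence there is a tame $t$, independent of $A$ and $A'$, such that each of these bases contains an element $s$ with
$$\|AsA'\|\ge e^{-t(v)}\|A\|\|s\|\|A'\|.$$
The elements of $\Phi$ that violate this inequality therefore lie in a hyperplane. This proves (5).

To obtain (6), apply (5) to the last $n_0$ increments, or to the first $n_0$, conditionally on the others. For a vector $y$, take $A'=y\otimes f_\alpha$. ∎

## 4. Limit flags

Give $\mathbf P(V_\alpha\otimes K_v)$ the complete separable metric $\mathrm d([x],[y])=\|x\wedge y\|/(\|x\|\|y\|)$.

**Proposition 3.** *If $\alpha\in\Theta_v$, then for every $\epsilon>0$,*
$$\sup_{x,y}\mathbb P\big(\mathrm d(w_nx,w_ny)>\epsilon\big)\longrightarrow0.\tag{7}$$
*Moreover, there is a tame function $t_0$ such that $\alpha\circ\kappa_v\le t_0(v)$ on $\Gamma^+$ whenever $\alpha\notin\Theta_v$.*

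*Proof.* Let $\alpha\in\Theta_v$. We first show that
$$\mathrm{gap}(w_n)\to\infty\quad\text{in probability.}\tag{8}$$
Fix $\eta>0$, and take $n_0$ and $t$ from Lemma 2. Let $\gamma=\gamma_1\cdots\gamma_l$, with each $\gamma_i$ in the support of $\mu$.

For each multiple $i$ of $l$ in $[n_0,n-n_0-l]$, let $\Omega_i$ be the event $(g_{i+1},\dots,g_{i+l})=(\gamma_1,\dots,\gamma_l)$. These events are independent and have the same positive probability. By the law of large numbers, the average of the laws $\mathbb P(\,\cdot\mid\Omega_i)$ is within $o(1)$ of $\mathbb P$ in total variation.

Given $\Omega_i$, we have $w_n=w'\gamma w''$, where $w'$ and $w''$ are independent products of at least $n_0$ increments. Two applications of (6), followed by (3), give
$$\limsup_n\mathbb P\big(\mathrm{gap}(w_n)<\mathrm{gap}(\gamma)-4t(v)\big)\le2\eta.$$
By (2), $\mathrm{gap}(\gamma)$ can be arbitrarily large. Since $\eta$ is arbitrary, (8) follows.

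By (6), outside an event of probability $2\eta$,
$$\mathrm d(w_nx,w_ny)\le\frac{\|\wedge^2w_n\|\,\|x\|\|y\|}{\|w_nx\|\|w_ny\|}\le e^{2t(v)-\mathrm{gap}(w_n)}.$$
This proves (7).

For the last assertion, take $t$ from Lemma 2 with $\eta=1/2$. Suppose that $\gamma\in\Gamma^+$ has $\mathrm{gap}(\gamma)>2t(v)$. By (5) and (3), for each $g\in\Gamma^+$ there is $s\in\Gamma^+$ with
$$\mathrm{gap}(gs\gamma)\ge\mathrm{gap}(g)+\mathrm{gap}(\gamma)-2t(v).$$
Iterating shows that $\alpha\in\Theta_v$. So $t_0=2t$ works. ∎

Apply (7) with $y=g_{n+1}\cdots g_{n'}x$. This shows that $w_nx$ is Cauchy in probability. Its limit $\xi_{v,\alpha}$ does not depend on $x$, and it satisfies $\xi_{v,\alpha}=w_n\cdot(\xi_{v,\alpha}\circ\theta^n)$.

We identify $\mathcal F_v$ with the orbit of $([e_\alpha])_{\alpha\in\Theta_v}$, which is closed. Then $\xi_v=(\xi_{v,\alpha})_{\alpha\in\Theta_v}$ lies in $\mathcal F_v$. This is the limit flag.

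We now introduce two quantities that measure failure of alignment. For $g,g'\in G(K)$ and $\xi=([x_\alpha])\in\mathcal F_v$, put
$$D_v(g,g')=\ell_v(g)+\ell_v(g')-\ell_v(gg'),\qquad\beta_v(g,\xi)=\sum_{\alpha\in\Theta_v}\log\frac{\|\rho_\alpha g\|\,\|\rho_\alpha(g)^{-1}x_\alpha\|}{\|x_\alpha\|}.$$
Both are nonnegative. With $\eta,n_0,t$ as in Lemma 2, and for $n\ge n_0$, we have
$$\mathbb E\,D_v(gw_n,g')\le|\Delta|\,t(v)+2\eta\,\ell_v(g'),\tag{9}$$
$$\mathbb E\big(\beta_v(w_n,\xi_v)\mid g_1,\dots,g_n\big)\le|\Delta|\,t(v)+2\eta\,\ell_v(w_n).\tag{10}$$

Indeed, by (6) the $\alpha$-term in (9) exceeds $t(v)$ with probability at most $\eta$. It never exceeds $\log\|\rho_\alpha g'\|+\log\|\rho_\alpha g'^{-1}\|$, and these bounds sum to $2\ell_v(g')$.

The $\alpha$-term in (10) is $\log(\|w_n\|\|y\|/\|w_ny\|)$, where
$$[y]=g_{n+1}\cdots g_{n+n_0}\cdot(\xi_{v,\alpha}\circ\theta^{n+n_0}).$$
The same argument applies, using the second inequality in (6).

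## 5. The flags determine the position up to small height

**Lemma 4.** *There is a tame function $c$ such that, for all $v$, all $w,w'\in\Gamma^+$ and all $\xi\in\mathcal F_v$,*
$$\ell_v(w^{-1}w')\le C\big(|\kappa_v(w)-\kappa_v(w')|+\beta_v(w,\xi)+\beta_v(w',\xi)\big)+c(v).$$

*Proof.* **Step 1: unipotent elements.** There is a tame $c_1$ such that, for all $u\in U(K_v)$,
$$\ell_v(u)\le C\sum_\alpha\log\|f_\alpha\circ\rho_\alpha(u)\|+c_1(v).\tag{11}$$

To see this, grade $K[U]$ positively by a regular cocharacter. Consider the functions $u\mapsto f_\alpha(\rho_\alpha(u)y)$, where $y$ runs over the basis vectors of non-highest weight. They are homogeneous of positive degree. Their only common zero is the identity, since the common stabilizer of the lines $[f_\alpha]$ is the opposite Borel subgroup.

By the Nullstellensatz and the graded Nakayama lemma, $K[U]$ is finite over the algebra generated by these functions. So each matrix entry of each $\rho_\alpha(u)$ satisfies a fixed monic equation over that algebra. The usual bound on the roots of a monic polynomial gives (11).

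**Step 2: comparing the two decompositions.** Choose $b\in\mathcal K_v$ with $\xi=b\cdot([e_\alpha])_{\alpha\in\Theta_v}$. Write $b^{-1}w=aub_1$, with $a\in T(K_v)$, $u\in U(K_v)$ and $b_1\in\mathcal K_v$. Put $\sigma=\log|a|$, $\kappa=\kappa_v(w)$ and $\beta=\beta_v(w,\xi)$. By definition,
$$\beta=\sum_{\alpha\in\Theta_v}\chi_\alpha(\kappa-\sigma).$$
For every $\alpha\in\Delta$ and every weight $\psi$ of $V_\alpha$, the scalar $\psi(a)$ is an eigenvalue of $\rho_\alpha(au)$. Hence
$$\psi(\sigma)\le\chi_\alpha(\kappa).\tag{12}$$
In particular $\chi_\alpha(\kappa-\sigma)\ge0$ for all $\alpha$, and $\chi_\alpha(\kappa-\sigma)\le\beta$ for $\alpha\in\Theta_v$.

Now let $\alpha\notin\Theta_v$. Let $W'$ be the group generated by the reflections in the roots of $\Delta\setminus\Theta_v$, and put $\bar\chi=\sum_{\omega\in W'}\omega\chi_\alpha$. By (12),
$$\chi_\alpha(\kappa-\sigma)\le\sum_{\omega\in W'}\big(\chi_\alpha(\kappa)-(\omega\chi_\alpha)(\sigma)\big)=\sum_{\omega\in W'}(\chi_\alpha-\omega\chi_\alpha)(\kappa)+\bar\chi(\kappa-\sigma).$$
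Each $\chi_\alpha-\omega\chi_\alpha$ is a combination of roots in $\Delta\setminus\Theta_v$. So the first term on the right is at most $Ct_0(v)$, by Proposition 3. The weight $\bar\chi$ is $W'$-invariant, hence a combination of the $\chi_{\alpha'}$ with $\alpha'\in\Theta_v$. So the second term is at most $C\beta$. We conclude that
$$|\kappa-\sigma|\le C(\beta+t_0(v)).\tag{13}$$

**Step 3: conclusion.** Since $f_\alpha\circ\rho_\alpha(au)=\chi_\alpha(a)\,f_\alpha\circ\rho_\alpha(u)$, we have $\log\|f_\alpha\circ\rho_\alpha(u)\|\le\chi_\alpha(\kappa-\sigma)$. So (11) gives
$$\ell_v(u)\le C|\kappa-\sigma|+c_1(v).$$
Decompose $b^{-1}w'=a'u'b_1'$ in the same way, with the same $b$. Then
$$\ell_v(w^{-1}w')\le\ell_v(u)+\ell_v(a^{-1}a')+\ell_v(u'),\qquad\ell_v(a^{-1}a')\le C|\sigma-\sigma'|.$$
The lemma follows from (13), applied to $w$ and to $w'$. ∎

For the rest of Sections 5 and 6, fix a product formula satisfying the hypothesis of Theorem B. Choose $M_0\subset M$ of finite positive measure on which $\Theta_v\neq\emptyset$. By (8) and dominated convergence, $\mathbb E\int_{M_0}e^{-\ell_v(w_n)}d\lambda\to0$. Jensen's inequality then gives
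$$\mathrm{ht}(w_n)\to\infty\quad\text{in probability.}\tag{14}$$

Given a block length $L$, put $B_i=g_{(i-1)L+1}\cdots g_{iL}$. Let $Z_N$ be the unordered multiset $\{B_1,\dots,B_N\}$.

**Proposition 5.** *For every $\epsilon>0$ there is an $L$ such that the following holds for all large $N$. Suppose that two copies of the walk are coupled so that $Z_N=Z_N'$ almost surely, and so that $\xi_v=\xi_v'$ almost surely for each $v\in M$. Then*
$$\mathbb P\big(\mathrm{ht}(w_{NL}^{-1}w_{NL}')>\epsilon\,\mathrm{ht}(w_{NL})\big)\le\epsilon.$$

*Proof.* Fix a small $\eta>0$. Take $n_0,t$ from Lemma 2 and $c$ from Lemma 4. Choose $R>0$ with $\int(|\Delta|t+c)\,d\lambda\le\eta R$. By (14), choose $L\ge n_0$ with $\mathbb E\,\mathrm{ht}(w_L)>R$; this expectation may be infinite.

Write $w=w_{NL}$ and $w'=w_{NL}'$. Since we have no moments, we normalize by the random quantity
$$Y=\sum_{i=1}^N\big(R+\mathrm{ht}(B_i)\big).$$
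It is a function of $Z_N$, so it is the same for both copies. Put
$$\mathcal D_v=\Big|\sum_i\kappa_v(B_i)-\kappa_v(w)\Big|=\sum_i\ell_v(B_i)-\ell_v(w)=\sum_{i=2}^ND_v(B_1\cdots B_{i-1},B_i).$$
The second equality holds because each $\log\|\rho_\alpha(\cdot)\|$ is subadditive. Put $\mathcal D=\int\mathcal D_v\,d\lambda$.

**The total defect is small.** Let $Y_i=Y-\mathrm{ht}(B_{i-1})$, which does not depend on $B_{i-1}$. Apply (9) conditionally on all blocks except $B_{i-1}$, and integrate over $v$. Since $Y\ge Y_i$, we obtain
$$\mathbb E\frac{\mathcal D}Y\le2\eta\,\mathbb E\sum_{i=2}^N\frac{R+\mathrm{ht}(B_i)}{Y_i}\le6\eta.\tag{15}$$
For the last inequality, note that each summand is at most $1$, and that $Y_i\ge Y/2$ for all but at most one index $i$.

**The copies are close relative to $Y$.** Since $Z_N=Z_N'$, we have $|\kappa_v(w)-\kappa_v(w')|\le\mathcal D_v+\mathcal D_v'$. For each fixed $v$, apply Lemma 4, divide by $Y$, and take expectations using (10). This gives
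$$\mathbb E\frac{\ell_v(w^{-1}w')}Y\le C\,\mathbb E\frac{\mathcal D_v+|\Delta|t(v)+2\eta\,\ell_v(w)+c(v)}Y.$$
Integrate over $v$. Using (15), $Y\ge R$ and $Y\ge\mathrm{ht}(w)$, we find
$$\mathbb E\big(\mathrm{ht}(w^{-1}w')/Y\big)\le C\eta.\tag{16}$$

**The height of $w$ is comparable to $Y$.** By the law of large numbers, $\sum_i\mathrm{ht}(B_i)\ge Y/2$ with probability $1-o(1)$. By (15), $\mathcal D\le Y/4$ with probability at least $1-24\eta$. When both hold,
$$\mathrm{ht}(w)=\sum_i\mathrm{ht}(B_i)-\mathcal D\ge Y/4.$$
By (16), the probability in the statement is therefore at most $4C\eta/\epsilon+24\eta+o(1)$. Take $\eta$ small enough. ∎

## 6. From small height to equality

Fix one of the representations $(\rho,V)=(\rho_\alpha,V_\alpha)$, and put $k=\dim\mathrm{End}\,V$. The next lemma is the only place where we use that $\int\log|a|_v\,d\lambda$ vanishes.

**Lemma 6.** *There are $\epsilon_0\in(0,1)$ and $H_0$ with the following property. For $r\in G(K)$, let $\mathcal A(r)\subset\mathrm{End}\,V$ be the unital algebra generated by*
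$$\big\{\rho(\gamma):\ \gamma\in G(K),\ \mathrm{ht}(\gamma)\le\epsilon_0\,\mathrm{ht}(r),\ \mathrm{ht}(r^{-1}\gamma r)\le\epsilon_0\,\mathrm{ht}(r)\big\}.$$
*If $\mathrm{ht}(r)\ge H_0$, then $\mathcal A(r)\ne\mathrm{End}\,V$.*

*Proof.* Suppose that $\mathcal A(r)=\mathrm{End}\,V$. The spans of the products of at most $i$ generators increase strictly with $i$ until they stabilize. So there is a basis $\rho(\gamma_1),\dots,\rho(\gamma_k)$ consisting of products of at most $k$ generators. Both $\gamma_i$ and $r^{-1}\gamma_ir$ have height at most $k\epsilon_0\,\mathrm{ht}(r)$.

Let $Q$ and $Q'$ be the $k\times k$ matrices whose columns list the entries of $\rho(\gamma_i)$ and of $\rho(r^{-1}\gamma_ir)$ respectively. The map $X\mapsto\rho(r)^{-1}X\rho(r)$ has matrix $Q'Q^{-1}$. The entries of this matrix are all the products of an entry of $\rho(r)^{-1}$ with an entry of $\rho(r)$. Cramer's rule therefore gives
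$$\log\|\rho(r)\|_v+\log\|\rho(r)^{-1}\|_v\le C\sum_i\big(\ell_v(\gamma_i)+\ell_v(r^{-1}\gamma_ir)\big)-\log|\det Q|_v+C\log^+|2|_v.$$

Integrate over $v$. The determinant term vanishes by the product formula. By (1), we obtain $\mathrm{ht}(r)\le C'(\epsilon_0\,\mathrm{ht}(r)+1)$, where $C'\ge1$ depends only on $G$ and the product formula. Take $\epsilon_0=1/(2C')$ and $H_0>2C'$. ∎

**Proof of Theorem B for simple adjoint $G$.** The path space has separable $L^2$. So there is a countable set $S\subset M$ such that every $\xi_v$, $v\in M$, is almost surely a function of $\xi=(\xi_v)_{v\in S}$. By (E1), it suffices to prove that $h(\mu\mid\xi)=0$.

**Parameters.** Fix an integer $m\ge1$, and put
$$\delta=(m+k)^{-k},\qquad\epsilon=\min\Big\{\frac\delta{8(k+1)},\ \frac{\epsilon_0}{4(m+k)}\Big\}.$$
Take $L$ from Proposition 5 for this $\epsilon$. Let $W$ be the span of the matrix coefficients of the action $X\mapsto\rho(s)^{-1}X\rho(s)$ on $\mathrm{End}\,V$. By Lemma 1, choose $n_1$ such that
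$$\mathbb P(\varphi(w_{n_1})=0)\le\delta/(8k)\qquad\text{for all }0\ne\varphi\in W.\tag{17}$$

Let $n=NL$, with $N$ large. For $1\le j\le m+k$, put $X_j=g_{(j-1)n+1}\cdots g_{jn}$. Write $X_j=s_jr_j$, where $s_j$ is the product of the first $n_1$ of these increments.

**The coupling.** The side information is
$$J=\big(Z_{mN},\ g_{mn+1},\dots,g_{(m+k)n}\big).$$
Take two copies of the walk that share $(\xi,J)$ and are conditionally independent given $(\xi,J)$. For $m\le j\le m+k$, put $\gamma_j=w_{jn}^{-1}w_{jn}'$. The two copies have the same $Z_{jN}$ for these $j$, and
$$\gamma_j=X_j^{-1}\gamma_{j-1}X_j\qquad(m<j\le m+k).$$
We claim that, for large $N$,
$$\mathbb P(w_{mn}=w_{mn}')\ge\delta/2.\tag{18}$$
To prove this, we consider four events.

**(a)** For every $m<j\le m+k$, we have $\mathrm{ht}(X_j)=\max_{i\le j}\mathrm{ht}(X_i)$.

The $X_j$ are independent and identically distributed. Breaking ties at random shows that (a) has probability at least $\prod_{j=m+1}^{m+k}j^{-1}\ge\delta$.

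**(b)** For every $m\le j\le m+k$, we have $\mathrm{ht}(\gamma_j)\le\epsilon\,\mathrm{ht}(w_{jn})$.

By Proposition 5, (b) fails with probability at most $\delta/8$.

**(c)** For every $m<j\le m+k$, we have $\mathrm{ht}(r_j)\ge H_0$ and $\mathrm{ht}(s_j)\le\frac{\epsilon_0}4\mathrm{ht}(r_j)$.

The law of $s_j$ does not depend on $N$. So by (14), (c) fails with probability $o(1)$.

For the last event, put $y_j=X_{m+1}\cdots X_{j-1}s_j$, and define
$$E_m=\mathrm{End}\,V,\qquad E_j=E_{j-1}\cap\rho(y_j)\,\mathcal A(r_j)\,\rho(y_j)^{-1}.$$
Call $j$ *bad* if $\mathrm{ht}(r_j)\ge H_0$, the algebra $E_{j-1}$ contains $\rho(\gamma)$ for some $\gamma\in G(K)\setminus\{1\}$, and $E_j=E_{j-1}$.

**(d)** No $j$ with $m<j\le m+k$ is bad.

To estimate the probability that $j$ is bad, condition on $X_{m+1},\dots,X_{j-1}$ and $r_j$. Suppose that the first two conditions for badness hold. Fix a corresponding $\gamma$, and put
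$$\tilde\gamma=(X_{m+1}\cdots X_{j-1})^{-1}\,\gamma\,(X_{m+1}\cdots X_{j-1}).$$
If $j$ is bad, then $\rho(s_j^{-1}\tilde\gamma s_j)\in\mathcal A(r_j)$.

The conjugacy class of $\tilde\gamma$ generates the simple group $G(K)$. The algebra $\mathcal A(r_j)$ is proper by Lemma 6, and it contains the inverses of its invertible elements. By Burnside's theorem, it cannot contain the image of the whole conjugacy class. So there is a linear form $\psi$, vanishing on $\mathcal A(r_j)$, such that $s\mapsto\psi(\rho(s^{-1}\tilde\gamma s))$ is a nonzero element of $W$.

Since $s_j$ is independent of the conditioning, (17) shows that $j$ is bad with probability at most $\delta/(8k)$. Hence (d) fails with probability at most $\delta/8$.

**Proof of the claim.** For large $N$, all four events hold with probability at least $\delta/2$. Assume that they do, and let $m<j\le m+k$. By (a), both $w_{(j-1)n}$ and $w_{jn}$ have height at most $(m+k)\,\mathrm{ht}(X_j)$. By (b) and (c),
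$$\max\{\mathrm{ht}(\gamma_{j-1}),\mathrm{ht}(\gamma_j)\}\le\tfrac{\epsilon_0}4\mathrm{ht}(X_j)\le\tfrac{\epsilon_0}2\mathrm{ht}(r_j).$$
Therefore $y_j^{-1}\gamma_my_j=s_j^{-1}\gamma_{j-1}s_j$ has height at most $\epsilon_0\,\mathrm{ht}(r_j)$. So does its conjugate by $r_j$, which is $\gamma_j$. Thus $\rho(y_j^{-1}\gamma_my_j)\in\mathcal A(r_j)$.

It follows that $\rho(\gamma_m)$ lies in every $E_j$. If $\gamma_m\ne1$, then by (d) the dimension of $E_j$ drops at each of the $k$ steps. This gives $E_{m+k}=0$, which is absurd. So $\gamma_m=1$, and (18) is proved.

**The entropy bound.** By conditional independence, (18) says that the expectation of $\mathbb P[w_{mn}\mid\xi,J]$ is at least $\delta/2$. Hence $\mathbb P[w_{mn}\mid\xi,J]\ge\delta/4$ with probability at least $\delta/4$. We also have
$$\mathbb P[w_{mn}\mid\xi]\ge\mathbb P[w_{mn}\mid\xi,J]\;\mathbb P[J\mid\xi].$$
Summing over the values of $J$ shows that $\mathbb P[J\mid\xi]\ge\mathbb P[J]/n$ outside an event of probability at most $1/n$. By (E2) and the law of large numbers, $-\frac1n\log\mathbb P[J]\to kH(\mu)$ in probability.

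So, with probability at least $\delta/4-o(1)$,
$$-\log\mathbb P[w_{mn}\mid\xi]\le n\big(kH(\mu)+1\big).$$
By (E1), the left side divided by $mn$ converges almost surely to the constant $h(\mu\mid\xi)$. Therefore $h(\mu\mid\xi)\le(kH(\mu)+1)/m$. Since $m$ is arbitrary, $h(\mu\mid\xi)=0$. ∎

## 7. Completion of the proofs

### Reduction to simple groups

Let $G$ be connected and reductive, and let $\pi_i:G\to G_i$ be the projections to the simple factors of its adjoint group. The flag varieties and limit flags of $G$ are the products of those of the $G_i$.

The map $G\to G/[G,G]\times\prod_iG_i$ has finite kernel. The image of $w_n$ in $G/[G,G]$ depends only on the multiset of increments, so its entropy is $o(n)$ by (E2). Suppose that, for each $i$, a countable family $\xi^{(i)}$ of limit flags generates the boundary of the walk $\pi_i(w_n)$. Then any countable family $\xi$ of limit flags containing them all satisfies
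$$H(w_n\mid\xi)\le\sum_iH\big(\pi_i(w_n)\mid\xi^{(i)}\big)+o(n)=o(n).$$
By (E1), $\xi$ generates the Poisson boundary. This completes the proof of Theorem B. It also reduces Theorem A to the simple adjoint case, since we may take the union of the sets $S$ found for the factors.

### Proof of Theorem A

Let $G$ be simple and adjoint, with $\rho$ as in Section 6. We find a product formula to which Theorem B applies.

*Case 1: for some $\gamma\in\Gamma^+$, the matrix $\rho(\gamma)$ has an eigenvalue $z$ that is transcendental over the prime field.*

Complete $z$ to a transcendence basis of $K$, and let $F$ be the field generated by the other basis elements. Take the standard product formula over $F(z)$. The places above infinity have measure $1$, and they satisfy $|z|_v>1$. So the powers of $\gamma$ are unbounded at these places, and Theorem B applies.

*Case 2: all eigenvalues of elements of $\rho(\Gamma^+)$ are algebraic over the prime field.*

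In positive characteristic, every element of $\Gamma^+$ would then have finite order. So $\Gamma=\Gamma^+$ would be a torsion group, which is excluded. This cannot happen for finitely generated $\Gamma$, because finitely generated torsion linear groups are finite.

So the characteristic is zero. Choose a basis of $\mathrm{End}\,V$ in $\rho(\Gamma^+)$. The trace form is nondegenerate and takes algebraic values on $\rho(\Gamma^+)$. Hence every element of $\rho(\Gamma^+)$ has algebraic coordinates in this basis.

The $\overline{\mathbb Q}$-span of $\rho(\Gamma^+)$ is therefore a $\overline{\mathbb Q}$-form of $\mathrm{End}\,V$, and so it is conjugate to the standard matrix algebra. Thus $G$ has a $\overline{\mathbb Q}$-form whose points contain $\Gamma$. Every absolute value on $\overline{\mathbb Q}$ extends to $K$, and this does not change the limit flag. We may therefore assume that $K=\overline{\mathbb Q}$, and take the standard product formula over $\mathbb Q$.

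Torsion linear groups in characteristic zero are virtually abelian, by the Jordan–Schur theorem. So $\Gamma^+$ contains an element $\gamma$ of infinite order. The powers of $\rho(\gamma)$ have entries in one number field, and they are integral outside finitely many places. If they were bounded at those places too, there would be only finitely many of them. Hence they are unbounded at some place of that number field. The extensions of this place have positive measure, and Theorem B applies.

*Finiteness of $S$.* Suppose that $\Gamma$ is finitely generated. In both cases we used a standard product formula over a field $K_0$, and $\Gamma\subset G(K_1)$ for a finite extension $K_1$ of $K_0$.

The group $\Gamma$ is integral, and so $\mathcal F_v$ is a point, unless $v$ restricts to one of finitely many places of $K_1$. Moreover, $\xi_v$ is a limit of $K_1$-rational flags. So it is defined over the completion of $K_1$, and it depends only on the restriction of $v$ to $K_1$. Finitely many $v$ therefore suffice. ∎

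### Proof of Corollary C

We have $H(\mu^{*n})=nH(\mu)-H(g_1,\dots,g_n\mid w_n)$. By Fatou's lemma, the conditional entropy is lower semicontinuous in $\mu$. Hence $\limsup_iH(\mu_i^{*n})\le H(\mu^{*n})$. Since $h(\mu)=\inf_nH(\mu^{*n})/n$, it follows that $\limsup_ih(\mu_i)\le h(\mu)$.

For the lower bound, recall from [KV] that
$$I(g_1;w_n)=H(\mu^{*n})-H(\mu^{*(n-1)})\longrightarrow h(\mu).$$
Applying this to each $\mu_i$, choose $n_i\to\infty$ with $I_{\mu_i}(g_1;w_{n_i})\le h(\mu_i)+1/i$. Fix a finite set $S'\subset S$ and a point $x\in\prod_{v\in S'}\mathcal F_v$. Since $\mu_i\to\mu$ in total variation, for fixed $n$ and $\epsilon$ we have
$$\limsup_i\mathbb P_{\mu_i}\big(\mathrm d(w_{n_i}x,w_nx)>\epsilon\big)\le\sup_y\mathbb P_\mu\big(\mathrm d(w_ny,w_nx)>\epsilon\big).$$
By (7), the right side tends to $0$ as $n\to\infty$. So the law of $(g_1,w_{n_i}x)$ under $\mu_i$ converges weakly to the law of $(g_1,(\xi_v)_{v\in S'})$ under $\mu$.

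Mutual information is lower semicontinuous under weak convergence, and $I(g_1;w_nx)\le I(g_1;w_n)$. Therefore
$$\liminf_ih(\mu_i)\ge I\big(g_1;(\xi_v)_{v\in S'}\big).$$
As $S'$ increases to $S$, the right side tends to $h(\mu)$, by Theorem A and (E1). ∎
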